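\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fG}{{\mathfrak G}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\te}{\theta}
\newcommand{\om}{\omega}
\newcommand{\sig}{\sigma}
\newcommand{\del}{\delta}
\newcommand{\gam}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}

\begin{document}
\title[Limit theorems and Fermi acceleration]{Limit theorems and Fermi acceleration for time dependent Anosov systems}
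\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
In this paper we will prove Fermi acceleration, together with limit theorems for the energy, for a class of smooth time dependent mechanical systems. A particle moves on a closed manifold whose metric changes with time, possibly under additional electromagnetic forces, and each frozen metric has an Anosov geodesic flow. Consider any periodic deformation which changes the volume normalized length of at least one closed geodesic. We will show that the energy grows like $t^{2+o(1)}$ on a set of initial conditions whose proportion in a high energy level tends to one. On this set the normalized speed converges in distribution to a Gamma law, and the rescaled speed converges to a squared Bessel process. These laws were predicted in the physics literature, while the rigorous results on such systems concerned the existence of special accelerating orbits. The acceleration and the Gamma law also hold for non-stationary deformations. The proofs rely on a uniform Ruelle-Perron-Frobenius theorem for the frozen flows and on its stability in time.
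\end{abstract}
\maketitle

\section{Introduction}

For a single hyperbolic map, limit theorems are usually deduced from a spectral gap of the transfer operator. When the map changes with time, the role of the gap is played by a Ruelle-Perron-Frobenius (RPF) theorem for compositions of operators. Conze and Raugi \cite{CR} obtained a central limit theorem in this way. Hafouta \cite{H} combined a complex RPF theorem with a stability result for it, and proved Berry-Esseen, local limit and deviation theorems for sequences of expanding maps. Optimal rates with no condition on the growth of the variance were later found in \cite{DH}. For sequences of billiard maps we refer to \cite{SYZ,DeL}.

In these results the sequence of maps does not depend on the orbit. The mechanical systems which motivate them behave differently. A moving constraint does work on the particle, this work is a Birkhoff sum along the orbit, and the resulting change of speed determines which maps the particle will see later. In \cite{SYZ}, for instance, this feedback is removed by letting the particle keep its energy. What happens to the energy when the feedback is kept is the problem of Fermi acceleration \cite{Fe,Ul}. Loskutov, Ryabov and Akinshin \cite{LRA} conjectured, for billiards, that a periodically driven system accelerates when its frozen dynamics is chaotic. Following Ott \cite{Ott}, Jarzynski \cite{J} derived heuristically a diffusion equation for the energy. For a particle in a moving container it predicts linear growth of the speed, with a universal limit law \cite{JS}.

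The rigorous results are of two kinds. Following Mather, orbits with unbounded energy were constructed in \cite{BT,DLS} for geodesic flows with a periodic potential. Gelfreich and Turaev \cite{GT} constructed them for general slowly driven chaotic Hamiltonians. These orbits shadow chosen periodic orbits, and the constructions give no lower bound on their measure. Results of the second kind are statistical, and they are the closest to this paper. Dolgopyat \cite{D05} proved diffusion limits for fully coupled systems with hyperbolic fast maps, and Dolgopyat and Liverani \cite{DL} did so for the energies of weakly coupled geodesic flows. Chernov and Dolgopyat \cite{CD} treated the Galton board, which is autonomous and turns out to be recurrent. We also refer to the survey \cite{D08}, and we mention unpublished work of Dolgopyat and de la Llave on periodic forcing with a fixed negatively curved metric. A fixed metric is the degenerate case of our setup, and it is not treated here.

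In this paper we will establish the predicted picture for mechanical systems whose kinetic energy is given by a time dependent metric with Anosov frozen geodesic flows. We will show that most high energy orbits accelerate forever, and we will find their rate of acceleration and the limit law of their speed. The deformation need not be small, slow or generic. For periodic families of negatively curved metrics, the only excluded ones are those obtained from a single metric by rescalings and changes of coordinates. To our knowledge, acceleration on a set of positive measure was not proved before for any deformation of this kind. Billiards with moving walls are not covered, and the conjecture of \cite{LRA} in its original form is not settled here.

The main difficulty is that at speed $v$ the mean gain of speed per unit of length is of order $1/v$, while the fluctuations are of order $1$. The mean must therefore be computed with an error $o(1/v)$, at all times. We will use the perturbed test function method of \cite{PSV}. The corrector which this method requires is only a distribution, but it can be integrated over expanding wave fronts, and so can its time derivative. Our norms and Lasota-Yorke inequalities are variants of those in \cite{GL,BL}, and the use of fronts follows the standard pairs of \cite{D05}. We will give complete proofs, since we need estimates which are uniform in the metric.

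\section{Time dependent mechanical systems: preliminaries and main results}\label{Sec2}

Let $N$ be a closed connected $C^\infty$ manifold of dimension $d\geq2$. For each $t\in\bbR$ let $g_t$ be a Riemannian metric, $B_t$ a $2$-form and $F_t$ a $1$-form on $N$. Denote by $|p|_t$ the $g_t$-norm of a covector, set $H=\frac12|p|_t^2$, and consider on $T^*N$ the equations
\begin{equation}\label{Newton}
\dot q=\partial_pH,\qquad \dot p=-\partial_qH+B_t(\dot q,\cdot)+F_t(q).
\end{equation}
They include the equations of motion of every Lagrangian of the form $\frac12g_t(\dot q,\dot q)+\alpha_t(\dot q)-V_t(q)$, where $\alpha_t$ is a $1$-form. The speed of the particle is $v(t)=|p(t)|_t$.

\begin{assumption}\label{Ass1}
(i) The tensors $g_t,B_t,F_t$ are $C^\infty$ in $(t,q)$, and each of their derivatives is bounded.

(ii) The $C^\infty$ closure $\fG$ of $\{g_t\}$ consists of Riemannian metrics with Anosov geodesic flows.

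(iii) The volume of $(N,g_t)$ does not depend on $t$.
\end{assumption}

The set $\fG$ is compact, and (ii) holds when the metrics are uniformly positive definite and uniformly negatively curved.

\begin{remark}\label{Vol}
Condition (iii) is only a normalization. In general, let $a(t)=\text{Vol}(g_t)^{1/d}$. Replacing $g_t$ by $a^{-2}g_t$, $F_t$ by $a^2F_t$ and the time by $\int_0^ta^{-2}$ gives a system of the form \eqref{Newton} with the same orbits and unit volume. Its speed is $a(t)v(t)$, and periodicity is preserved.
\end{remark}

Let $M$ be the bundle of rays in $T^*N$, and let $S_q$ be its fiber over $q$. We identify $M$ with each of the bundles $\{|p|_t=1\}$. Denote by $X_t$, $\Phi_t^s$ and $\mu_t$ the geodesic vector field, the geodesic flow and the Liouville probability measure of $g_t$, all viewed on $M$. In terms of the ray $x$ and the speed $v>0$, the equations \eqref{Newton} become
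\begin{equation}\label{Red}
\dot x=vX_t(x)+X_t^B(x)+v^{-1}X_t^F(x),\qquad \dot v=vb_t(x)+e_t(x).
\end{equation}
Here $X^B_t,X^F_t$ are smooth vector fields tangent to the fibers. If $\xi$ is the unit velocity which corresponds to $x$, then
\[
b_t(x)=\partial_t\log|p|_t=-\tfrac12(\partial_tg_t)(\xi,\xi),\qquad e_t(x)=F_t(\xi).
\]
The measure $\mu_t$ of a set of rays is proportional to the symplectic volume of its part in $\{|p|_t\leq1\}$. By (iii) the factor does not depend on $t$, so $\mu_t=(|p|_0/|p|_t)^d\mu_0$. Moreover, $e_t$ is odd and $X_t^B$ generates rotations of the fibers. Hence, for all smooth $h$,
\begin{equation}\label{Liou}
\partial_t\mu_t=-d\,b_t\mu_t,\qquad \mu_t(b_t)=\mu_t(e_t)=0,\qquad \mu_t(X_t^Bh)=0.
\end{equation}
Correlations of smooth functions decay exponentially for each Anosov geodesic flow \cite{Li}, and so we can set
\[
D(t)=\int_0^\infty\mu_t(b_t\cdot b_t\circ\Phi_t^s)\,ds,\qquad \Sigma(t)=\int_0^tD(r)\,dr.
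\]

\begin{assumption}\label{Ass2}
There is $P>0$ such that $\inf_t\big(\Sigma(t+P)-\Sigma(t)\big)>0$.
\end{assumption}

Throughout the paper $C,c>0$ and $\te\in(0,1)$ denote constants which may change from line to line. Unless stated otherwise, they depend only on the data in the assumptions.

We next formulate the two results about the frozen flows on which the proofs are based. Fix a Riemannian metric on $M$. For $g\in\fG$ write $TM=E^u\oplus E^{cs}$, where $E^{cs}=\bbR X\oplus E^s$. A \emph{front} is a smooth immersion $W$ of the sphere $S$ of dimension $d-1$ into $M$. It induces on $S$ a metric, a covariant derivative $\nabla$ and a volume, and $\int_W$ denotes integration with respect to this volume. The \emph{slope} of $W$ is the least $a$ such that $|\xi^{cs}|\leq a|\xi^u|$ for all vectors $\xi$ tangent to $W$.

We call $W$ \emph{$A$-regular} if its slope is at most $A$ and, in exponential coordinates at each of its points, it is locally the graph over its tangent space of a function whose derivatives of orders $2,\dots,5$ at the origin are bounded by $A$. The fibers $S_q$ are transversal to $E^{cs}$ (see \cite{Kl}), so they are regular uniformly in $q$ and $g$.

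Fix a large $A$, and let $\fF_g$ be the set of all fronts $\Phi^s\circ W$, where $s\geq0$ and $W$ is $A$-regular. For a function, or a section of $TM$ along $W$, put $\|\psi\|_j=\sum_{i\leq j}\int_W|\nabla^i\psi|$. For $h\in C^\infty(M)$ and $j=1,2$ set
\[
|h|_j=\sup_{W\in\fF_g}\sup_{\|\psi\|_j\leq1}\Big|\int_W\psi h\Big|,\qquad
|h|_*=\sup_{W\in\fF_g}\sup_{\|Y\|_2\leq1}\Big|\int_WYh\Big|,
\]
and $\|h\|=|h|_1+|h|_*$. Here $Y$ need not be tangent to $W$. Finally, fix a smooth probability density $k$ supported in $(1,2)$, and let
\[
Kh=\int k(s)\,h\circ\Phi^s\,ds.
\]
For $g=g_t$ we write $K_t$, and the norms of an object with index $t$ are those of $g_t$.

\begin{theorem}\label{RPF}
Under Assumption \ref{Ass1}, for every sufficiently large $A$ there are $C$ and $\te$ such that for all $g\in\fG$, $n\geq0$ and smooth $h$ with $\mu(h)=0$,
\[
\|K^nh\|\leq C\te^n\|h\|.
\]
\end{theorem}

By a \emph{centered family} we mean a smooth function $f_t(x)$ on $\bbR\times M$, bounded together with each of its derivatives, such that $\mu_t(f_t)=0$ for all $t$.

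\begin{theorem}\label{Stab}
Under Assumption \ref{Ass1}, for every centered family $f$ there is $C_f$ such that $|\partial_t(K_t^nf_t)|_2\leq C_f\te^n$ for all $t$ and $n$.
\end{theorem}

\subsection{Probabilistic limit theorems}
\subsubsection{The variance}
Each nontrivial free homotopy class contains exactly one closed geodesic of $g_t$ (see \cite{Kl}). By the length of a closed geodesic, as a function of $t$, we mean the length of the one in a fixed class.

\begin{theorem}\label{Var}
Under Assumption \ref{Ass1} the function $D$ is bounded, continuous and nonnegative. If $g_t$ is periodic, then Assumption \ref{Ass2} holds if and only if the length of some closed geodesic is not constant. If in addition the metrics are negatively curved, then it fails only when $g_t=\psi_t^*g_0$ for a smooth family of diffeomorphisms $\psi_t$.
\end{theorem}

\subsubsection{Acceleration}
Let $\cE\subset T^*N$ be the set of initial conditions at time $0$ for which $v(t)\to\infty$. Let $m_{v_0}$ be the Liouville probability measure on the level $\{|p|_0=v_0\}$.

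\begin{theorem}\label{Acc}
Suppose that Assumptions \ref{Ass1} and \ref{Ass2} hold.

(i) For every $\del>0$ there is $C_\del$ such that for all $v_0\geq1$,
\[
m_{v_0}(\cE)\geq1-C_\del\,v_0^{1-d+\del}.
\]
In particular, $\cE$ has infinite Lebesgue measure.

(ii) For Lebesgue almost every point of $\cE$ we have $H(t)=t^{2+o(1)}$ as $t\to\infty$.
\end{theorem}

\subsubsection{The limit laws}
\begin{theorem}\label{Lim}
Suppose that Assumptions \ref{Ass1} and \ref{Ass2} hold. Let $m$ be any absolutely continuous probability measure on $T^*N$ with $m(\cE)=1$.

(i) For every $z>0$,
\[
\lim_{t\to\infty}m\{v(t)\leq z\Sigma(t)\}=\frac1{(d-1)!}\int_0^zy^{d-1}e^{-y}\,dy.
\]

(ii) Suppose also that $\Sigma(t)/t\to D_*$, which is automatic in the periodic case. Let $Z$ be the diffusion on $[0,\infty)$ with generator $D_*(z\,\partial_z^2+d\,\partial_z)$, a multiple of the squared Bessel process of dimension $2d$. Then, as $T\to\infty$, the process $(v(T\tau)/T)_{\tau\geq0}$ converges weakly in $C[0,\infty)$ to $Z$. Under $m$ the limit starts at $0$, and under $m_T$ it starts at $1$.
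\end{theorem}

When $B=F=0$, starting at speed $1/\varepsilon$ is equivalent to starting at speed $1$ and replacing $g_t$ by $g_{\varepsilon t}$. The statement about $m_T$ then says that the adiabatic invariant diffuses on the time scale $\varepsilon^{-2}$, as predicted in \cite{Ott,J}. We make no claim about the orbits outside $\cE$, since at low energies the system need not be hyperbolic.

\section{The uniform RPF theorem and its stability}

\subsection{The evolution of fronts}
By the compactness of $\fG$, the hyperbolicity constants are uniform and the splitting is uniformly continuous in $(g,x)$. For a front $W$ set $W_s=\Phi^s\circ W$. Let $\nabla_s$ be the derivative induced by $W_s$, and let $J_s$ be the density of the volume of $W_s$ with respect to that of $W$. Let $\pi_s$ be the orthogonal projection onto $(TW_s\oplus\bbR X)^\perp$. The next lemma is the usual graph transform (cf.\ \cite{HPS}).

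\begin{lemma}\label{Graph}
There is $A_*$ with the following property. For every $A'$ there are $C,s_0,\te$ such that if $W$ is $A'$-regular, then $W_s$ is $C$-regular for all $s\geq0$ and $A_*$-regular for $s\geq s_0$. Moreover, for $j=1,2$, every function $u$ on $S$ and every section $Y$ along $W$ we have, pointwise,
\begin{gather}
|\nabla_s^ju|\leq C\te^s\sum_{i=1}^j|\nabla_0^iu|,\qquad |\nabla_s^j\log J_s|\leq C,\label{Dist}\\
\sum_{i=0}^2|\nabla_s^i(\pi_sD\Phi^sY)|\leq C\te^s\sum_{i=0}^2|\nabla_0^iY|.\label{Normal}
\end{gather}
\end{lemma}

\begin{proof}
For some $\la>0$ the map $D\Phi^s$ expands $E^u$ by at least $ce^{\la s}$, while it is bounded on $E^{cs}$ uniformly in $s\geq0$. Hence the slope of $W_s$ is at most $Ce^{-\la s}$ times that of $W$. After a time which depends on $A'$ it stays below $1$.

From that time on, follow one point of the front in steps of length $\ell$. Write the front before and after a step as the graphs of functions $G$ and $\tilde G$ over its tangent spaces. The derivative of the step is block triangular. Its tangential block $Q$ satisfies $\|Q^{-1}\|\leq Ce^{-\la\ell}$. Its normal block satisfies $\|Q'\|\leq C$, because each class modulo the tangent space has a representative in $E^{cs}$ of comparable length. These constants do not depend on $\ell$ or $A'$. Differentiating $j$ times the identity which says that one graph is mapped onto the other, we get at the origin
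\[
D^j\tilde G=Q'\,D^jG\circ(Q^{-1})^{\otimes j}+R_j.
\]
Here $R_j$ is bounded in terms of $\ell$ and the derivatives of $G,\tilde G$ of order less than $j$. Fix $\ell$ so that $Q^{-1}$ and the linear part of this recursion have norms at most $\frac12$. Induction on $j$ gives the claims about regularity.

The inverse of a step, restricted to the front, contracts by $\frac12$ and has bounded second derivatives. The chain rule gives the first inequality in \eqref{Dist}. The second follows from the first, since $\log J_s$ is a sum of one step terms, each having bounded derivatives along the front at its own time.

Finally, $D\Phi^s$ maps $TW\oplus\bbR X$ to $TW_s\oplus\bbR X$. Therefore $\pi_sD\Phi^s$ is a product of one step maps between the orthogonal complements. A product of $n$ consecutive factors has norm at most $Ce^{-\la n\ell}$, because each class modulo $TW\oplus\bbR X$ has a representative in $E^s$ of comparable length. By \eqref{Dist}, each factor has bounded first and second derivatives along $W_s$. The Leibniz rule now gives \eqref{Normal}, with $C(1+s)^2e^{-\la s}$ on the right.
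\end{proof}

We take $A\geq2A_*$ so large that the fibers are $A/2$-regular. We also take $A\geq A_1$, where $A_1$ is the constant from Lemma \ref{True} below, which does not depend on $A$. The fronts in $\fF_g$ are uniformly regular, and $\mu$ is an average of smooth densities on the fibers. Hence, for smooth functions $u$ and vector fields $Y$ on $M$,
\begin{equation}\label{Elem}
\begin{gathered}
|\mu(h)|\leq C|h|_2\leq C|h|_1,\qquad \|h\|\leq C\|h\|_{C^1},\\
|uh|_2\leq C\|u\|_{C^2}|h|_2,\qquad |Yh|_2\leq C\|Y\|_{C^2}|h|_*.
\end{gathered}
\end{equation}

\subsection{Proof of Theorem \ref{RPF}}
Note that $K^nh=\int k^{*n}(s)\,h\circ\Phi^s\,ds$, and that the convolution power $k^{*n}$ is smooth and supported in $(n,2n)$.

\emph{Step 1: the test functions.} We have $\int_W\psi\cdot h\circ\Phi^s=\int_{W_s}\psi_sh$, where $\psi_s=\psi/J_s$. By \eqref{Dist}, $\|\psi_s\|_j\leq C\|\psi\|_j$ and $\|\psi_s\|_1\leq C\te^s\|\psi\|_1+C\|\psi\|_0$. In particular,
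\begin{equation}\label{Bdd}
|h\circ\Phi^s|_j\leq C|h|_j,\qquad j=1,2,\quad s\geq0.
\end{equation}
A front in $\fF_g$ is covered, with bounded multiplicity, by graphs of uniform size. Let $\|\psi\|_1\leq1$ and $\eta\in(0,1)$. Convolving in these charts, we can write $\psi=\psi'+\psi''$ with $\|\psi'\|_2\leq C/\eta$, $\|\psi''\|_1\leq C$ and $\|\psi''\|_0\leq C\eta$. Consequently,
\begin{equation}\label{LY0}
|K^nh|_1\leq C(\te^n+\eta)|h|_1+C\eta^{-1}|K^nh|_2.
\end{equation}

\emph{Step 2: a Lasota-Yorke inequality.} Let $\|Y\|_2\leq1$. Then $\int_WY(h\circ\Phi^s)=\int_{W_s}Y_sh$, where $Y_s=D\Phi^sY/J_s$. Write
\[
Y_s=Y_s^{\rm tan}+a_sX+\pi_sY_s
\]
with $Y_s^{\rm tan}$ tangent to $W_s$, and let $s\in(n,2n)$. By \eqref{Dist} and \eqref{Normal}, the third term contributes at most $C\te^n|h|_*$. The front has no boundary, so the first term contributes $-\int_{W_s}h\,{\rm div}\,Y_s^{\rm tan}$, which is at most $C_n|h|_1$ in absolute value. The second term contributes $\int_Wa_sJ_s\,\partial_s(h\circ\Phi^s)$. We average it against $k^{*n}$ and integrate by parts in $s$. Since $\|\partial_s(k^{*n}a_sJ_s)\|_1\leq C_n$, the result is at most $C_n|h|_1$, by \eqref{Bdd}.

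Thus $|K^nh|_*\leq C\te^n|h|_*+C_n|h|_1$. Fixing $n$ with $C\te^n\leq\frac12$ and iterating with the help of \eqref{Bdd}, we get for all $n$,
\begin{equation}\label{LY}
|K^nh|_*\leq C\te^n|h|_*+C|h|_1.
\end{equation}

\emph{Step 3: smoothing.} Choose vector fields $Y_1,\dots,Y_r$ which span $TM$ at every point. For $a\in\bbR^r$ let $\Theta_a$ be the time one map of $a\cdot Y=\sum a_iY_i$. Let $\beta$ be a smooth probability density supported in the unit ball, and set $I_\del h=\int\beta(a)\,h\circ\Theta_{\del a}\,da$. For small $\del$ the operator $I_\del$ has a smooth kernel, since $a\mapsto\Theta_a(x)$ is a submersion near $0$. Also,
\[
I_\del h-h=\del\int\!\!\int_0^1\beta(a)\,\big((a\cdot Y)h\big)\circ\Theta_{\tau\del a}\,d\tau\,da,
\]
and the maps $\Theta_{\tau\del a}$ send $A/2$-regular fronts to $A$-regular ones.

Let $W\in\fF_g$, $\|\psi\|_2\leq1$ and $\nu(h)=\int_W\psi K^nh$. By Lemma \ref{Graph} there is $n_0$ such that for $n\geq n_0$ the functional $\nu$ is an average of integrals over $A/2$-regular fronts, against test functions with bounded $\|\cdot\|_2$ norms. The same is true for $\mu$. Hence
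\begin{equation}\label{Smooth}
|\nu(h-I_\del h)|+|\mu(h-I_\del h)|\leq C\del|h|_*.
\end{equation}

\emph{Step 4: uniform equidistribution.} We claim that
\[
\varepsilon_n:=\sup_{g\in\fG}\sup\{|K^nu|_2:\ \|u\|_{C^1}\leq1,\ \mu(u)=0\}\to0.
\]
Apply \eqref{Smooth}, with $n_0$ in place of $n$, to $h=K^{n-n_0}u$. By \eqref{LY} we have $|h|_*\leq C$, and so
\[
|K^nu|_2\leq C\del+C_\del\|K^{n-n_0}u\|_{L^2(\mu)}.
\]
The flow is ergodic, and the Fourier transform of $k$ has modulus less than $1$ away from the origin. By the spectral theorem, $\|K^n(u-\mu(u))\|_{L^2(\mu)}$ decreases to $0$ for each $g$ and $u$. This quantity is continuous in $(g,u)$, and the unit ball of $C^1$ is relatively compact in $C^0$. By Dini's theorem the convergence is uniform, and the claim follows.

\emph{Step 5: contraction.} Let $\mu(h)=0$ and $n\geq n_0$, and put $\nu'=\nu-\nu(1)\mu$. Then $\nu(h)=\nu'(h)$, and $|\nu'(u)|\leq C\varepsilon_n\|u\|_{C^1}$ for all smooth $u$. Applying $\nu'$ to the kernel of $I_\del$, we get $\nu'(I_\del h)=\mu(\rho h)$ for a function $\rho$ with $\|\rho\|_{C^2}\leq C_\del\varepsilon_n$. By \eqref{Elem} and \eqref{Smooth},
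\[
|K^nh|_2\leq C\del|h|_*+C_\del\varepsilon_n|h|_1.
\]
We take $\del=\eta^2$ and substitute this in \eqref{LY0}. For every small $\eta$ and all large $n$ we obtain $|K^nh|_1\leq C\eta\|h\|$. Applying \eqref{LY} to $K^nh$ gives $\|K^{2n}h\|\leq C(\te^n+\eta)\|h\|$. This is at most $\frac12\|h\|$ for suitable $\eta$ and $n$ which do not depend on $g$. The operator $K$ preserves the mean, and its powers are bounded by \eqref{Bdd} and \eqref{LY}. The theorem follows.\qed

\subsection{Proof of Theorem \ref{Stab}}
We omit the index $t$, and allow the constants to depend on $f$. The derivative of $K$ in $t$ is
\[
\dot Kh=\int k(s)\,(Y_sh)\circ\Phi^s\,ds,\qquad Y_s=(\partial_t\Phi^s)\circ\Phi^{-s}.
\]
Hence $|\dot Kh|_2\leq C|h|_*$ and $\|\dot Kh\|_{C^1}\leq C\|h\|_{C^2}$. With $u_i=\dot KK^if$ we have
\[
\partial_t(K^nf)=K^n\partial_tf+\sum_{i<n}K^{n-1-i}u_i.
\]
By Theorem \ref{RPF}, $|u_i|_2\leq C\te^i$. Also, $\|u_i\|_{C^1}\leq C^{i+1}$. Using \eqref{Bdd} with the first bound and Theorem \ref{RPF} with the second, we get
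\[
|K^{n-1-i}(u_i-\mu(u_i))|_2\leq C\min(\te^i,C^i\te^{n-i})\leq C\te_1^n
\]
for some $\te_1<1$ which does not depend on $i$. Theorem \ref{RPF} applies also to $\partial_tf-\mu(\partial_tf)$. Thus $\partial_t(K^nf)$ differs from its mean by an exponentially small term. To estimate the mean, we differentiate the identity $\mu_t(K_t^nf_t)=0$ and use \eqref{Liou}:
\[
\mu(\partial_t(K^nf))=d\,\mu(b\,K^nf)=O(\te^n).\qed
\]

\subsection{Correctors}
For a centered family $f$ define the smooth functions
\[
\chi_n=\chi_n[f]=\sum_{i<n}K^i\tilde f,\qquad \tilde f=\int_0^2\Big(\int_s^\infty k\Big)f\circ\Phi^s\,ds.
\]

\begin{corollary}\label{Cor}
We have $X\chi_n=K^nf-f$, and for all $n\geq R\geq0$,
\begin{equation}\label{Tail}
\|\chi_n-\chi_R\|+|\partial_t(\chi_n-\chi_R)|_2\leq C_f\te^R.
\end{equation}
When $f=b$ we have, uniformly in $t$,
\begin{equation}\label{Means}
\mu(b\chi_R)=D+O(\te^R),\qquad \mu(\partial_t\chi_R)=d\,\mu(b\chi_R).
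\end{equation}
\end{corollary}

\begin{proof}
Integration by parts gives $X\tilde f=Kf-f$, and $X$ commutes with $K$. The family $\tilde f$ is centered, so \eqref{Tail} follows from Theorems \ref{RPF} and \ref{Stab}. Next,
\[
\chi_n=\int_0^\infty\Big(\int_s^\infty k^{*n}\Big)f\circ\Phi^s\,ds.
\]
Hence $\mu(b\chi_n[b])\to D$ by dominated convergence, and \eqref{Tail} gives the rate. The last identity follows by differentiating $\mu_t(\chi_R)=0$ and using \eqref{Liou}.
\end{proof}

In particular, $D$ is bounded and continuous.

\section{Limit theorems: proofs}

\subsection{Cutting off the low speeds}
Fix a smooth nondecreasing function $\sig_0$ which equals $\frac12$ on $(-\infty,0]$ and the identity on $[1,\infty)$. For a large parameter $v_*$ set $\sig(v)=v_*\sig_0(v/v_*)$. Then $\sig\geq v_*/2$ and $|\sig^{(j)}|\leq C_j\sig^{1-j}$. Consider on $M\times\bbR$ the system
\begin{equation}\label{Cut}
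\dot x=\sig(v)X_t+X^B_t+\sig(v)^{-1}X^F_t,\qquad \dot v=\sig(v)b_t+e_t.
\end{equation}
It agrees with \eqref{Red} when $v\geq v_*$, and $|\dot v|\leq C\sig(v)$.

Fix $t_0$, $q\in N$ and $v_0\geq v_*$. Let $\bbP$ be the uniform probability measure on $S=S_q$ with respect to $g_{t_0}$. Let $(x_t,v_t)$ be the solution of \eqref{Cut} which starts from $S\times\{v_0\}$ at time $t_0$, viewed as a function on $(S,\bbP)$. The constants below do not depend on $t_0,q,v_0$. Until $v_*$ is chosen in Section \ref{SecAcc}, they do not depend on $v_*$ either.

\begin{lemma}\label{True}
There is $A_1$ such that, if $v_*$ is large enough, then for all $t\geq t_0$ the map $W_t=x_t:S\to M$ is an $A_1$-regular front for $g_t$. Let $\nabla_t$ be the derivative it induces, and let $\rho_t$ be the density of $\bbP$ with respect to its volume. Then for $j=1,2$, $t_0\leq r\leq t$ and every function $u$ on $S$,
\begin{equation}\label{Dist2}
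|\nabla_t^jv_t|+|\nabla_t^j\log\rho_t|\leq C,\qquad |\nabla_t^ju|\leq C\te^{t-r}\sum_{i=1}^j|\nabla_r^iu|.
\end{equation}
\end{lemma}

\begin{proof}
We repeat the proof of Lemma \ref{Graph} for the immersion $(x_t,v_t):S\to M\times\bbR$, counting the $v$-direction as a part of $E^{cs}$. Consider first the frozen skew product
\begin{equation}\label{Skew}
(x,v)\mapsto\Big(\Phi_t^\ell x,\ v+\int_0^\ell b_t(\Phi_t^sx)\,ds\Big).
\end{equation}
Its derivative preserves $E^{cs}\times\bbR$ and is bounded there, uniformly in $\ell$. For $\xi\in E^u$, the $v$-component of the image is at most $C|D\Phi_t^\ell\xi|$. Hence a slope $a$ becomes at most $Ce^{-\la\ell}a+C$. So, for large $\ell$, a bound $a_0$ which is independent of $\ell$ and exceeds the slope of the fibers is improved to $a_0/2$. On fronts of slope at most $a_0$, the blocks $Q,Q'$ obey the same bounds as before. Fix $\ell$ so that $Q^{-1}$ and the linear parts of the recursions for $D^jG$ have norms at most $\frac14$.

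Now follow one solution of \eqref{Cut} along the times $t_{n+1}=t_n+\ell/\sig(v_{t_n})$. Rescale time by the constant $\sig(v_{t_n})$. On a neighborhood of fixed size of this solution, the vector field in \eqref{Cut} is then within $O(1/v_*)$, in $C^6$, of the generator $(X_{t_n},b_{t_n})$ of \eqref{Skew}. The splittings of $g_{t_n}$ and $g_{t_{n+1}}$ are also close. Hence for large $v_*$ the slope bound $a_0$ is preserved, and the above norms stay below $\frac12$.

The induction in Lemma \ref{Graph} involves only derivatives at the point which is followed, so it does not matter that the times $t_n$ depend on this point. It shows that the lifted front is uniformly regular and satisfies \eqref{Dist}, with the number of steps in place of $s$. A step takes less than one unit of time, and incomplete steps change only the constants. Since the slope is bounded, the projection to $M$ is a uniformly regular front, and $v_t$ has bounded derivatives along it.
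\end{proof}

\subsection{An approximate It\^o formula}
We will need weights. Fix $t_1\geq t_0$ and a constant $C_0$. Let $\Psi$ be a positive smooth function on $S$ with $|\nabla_{t_1}^j\log\Psi|\leq C_0$ for $j=1,2$. Let $\ka:\bbR\to[0,1]$ be smooth, with $|\ka'|+|\ka''|\leq C_0/\sig$. For $t\geq t_1$ and a function $u(t,x,v)$ set
\[
\Psi_t=\Psi\exp\Big(-\int_{t_1}^t\ka(v_r)\,dr\Big),\qquad \bbE_t[u]=\bbE[\Psi_t\,u(t,x_t,v_t)].
\]
By \eqref{Dist2}, the first two derivatives of $\log(\rho_t\Psi_t)$ and of $v_t$ along $W_t$ are bounded. Since $W_t\in\fF_{g_t}$, the definition of $|\cdot|_2$ gives, for smooth $w(v)$ and $h(x)$,
\begin{equation}\label{Key}
|\bbE_t[wh]|\leq C|h|_2\,\bbE_t\big[|w|+|w'|+|w''|\big].
\end{equation}
The constants in this subsection may depend on $C_0$. Primes denote derivatives in $v$, and we put
\[
L\vp=\sig\vp''+d\,\vp'.
\]

\begin{lemma}\label{Ito}
Let $\vp(t,v)$ be $C^1$ in $t$ and smooth in $v$. Let $\om(t,v)\geq0$ be such that, along the solutions,
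\begin{equation}\label{Hyp}
|\vp^{(j)}|\leq\om\sig^{1-j},\qquad |\partial_t\vp^{(j)}|\leq\om\sig^{-j},\qquad 1\leq j\leq5.
\end{equation}
For every $\eta>0$ there is $C_\eta$, which does not depend on $\vp$ or $\om$, such that for $t_2\geq t_1$,
\begin{multline*}
\Big|\bbE_{t_2}[\vp]-\bbE_{t_1}[\vp]-\int_{t_1}^{t_2}\bbE_t[\partial_t\vp+D(t)L\vp-\ka\vp]\,dt\Big|\\
\leq C_\eta\big(\bbE_{t_1}[\om]+\bbE_{t_2}[\om]\big)+\int_{t_1}^{t_2}\bbE_t\big[\om(\eta+C_\eta\ka+C_\eta/\sig)\big]\,dt.
\end{multline*}
\end{lemma}

\begin{proof}
We have $\frac d{dt}\bbE_t[u]=\bbE_t[\cA u]$, where
\[
\cA=\partial_t+\sig X+X^B+\sig^{-1}X^F+(\sig b+e)\partial_v-\ka.
\]
If $w=w(t,v)$, $f$ is a centered family and $\chi_n=\chi_n[f]$, then by Corollary \ref{Cor},
\begin{multline}\label{Gen}
\cA(w\chi_n)=\sig w(K^nf-f)+\sig w'\,b\chi_n+w(\partial_t+X^B)\chi_n\\
+(\partial_tw-\ka w+ew')\chi_n+\sig^{-1}w\,X^F\chi_n.
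\end{multline}
By \eqref{Elem} and \eqref{Tail}, the $|\cdot|_2$ norms of $\chi_n$, $b\chi_n$, $e\chi_n$, $\partial_t\chi_n$, $X^B\chi_n$ and $X^F\chi_n$ are bounded in $n$ and $t$. Moreover, $|K^nf|_2\to0$ uniformly in $t$.

First let $w$ be either $\vp''$ or $\vp'/\sig$. Then $|w^{(j)}|+|\partial_tw^{(j)}|\leq C\om\sig^{-1-j}$ for $0\leq j\leq3$. We integrate \eqref{Gen}, estimate all the terms except $\sig wf$ by \eqref{Key}, and let $n\to\infty$. This gives, for every centered family $f$,
\begin{equation}\label{Aver}
\Big|\int_{t_1}^{t_2}\bbE_t[\sig wf]\,dt\Big|\leq C_f\Big(\bbE_{t_1}[\om]+\bbE_{t_2}[\om]+\int_{t_1}^{t_2}\bbE_t[\om/\sig]\,dt\Big).
\end{equation}

Next take $w=\vp'$ and $f=b$. The term $-\sig\vp'b$ in \eqref{Gen} cancels the leading term of $\cA\vp$, and we get
\begin{multline}\label{Cancel}
\cA(\vp+\vp'\chi_n)=\partial_t\vp-\ka\vp+\sig\vp'K^nb\\
+\sig\vp''\,b\chi_n+\vp'\big((\partial_t+X^B)\chi_n+e\big)+r_n.
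\end{multline}
Here $r_n$ is the second line of \eqref{Gen}. By \eqref{Key},
\[
|\bbE_t[r_n]|\leq C\,\bbE_t[\om(\ka+1/\sig)],\qquad |\bbE_t[\vp'\chi_n]|\leq C\,\bbE_t[\om].
\]
The term with $K^nb$ disappears as $n\to\infty$.

In the remaining two terms of \eqref{Cancel} we replace $\chi_n$ by $\chi_R$, where $R$ is fixed. By \eqref{Tail} and \eqref{Key}, the error in the expectation is at most $C\te^R\bbE_t[\om]$. By \eqref{Liou} and \eqref{Means},
\[
b\chi_R=D+O(\te^R)+f^{(1)},\qquad (\partial_t+X^B)\chi_R+e=d\,D+O(\te^R)+f^{(2)}.
\]
Here the terms $O(\te^R)$ depend only on $t$, and $f^{(1)},f^{(2)}$ are centered families which depend on $R$. The terms with $D$ add up to $DL\vp$. The terms $\sig\vp''f^{(1)}$ and $\vp'f^{(2)}$ are estimated by \eqref{Aver}. It remains to choose $R$ so that $C\te^R\leq\eta$.
\end{proof}

\subsection{Acceleration}\label{SecAcc}
Fix $\gam\in(1,d)$, and set
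\[
\om_\gam(v)=\exp\Big(-\gam\int_{v_*}^v\frac{dy}{\sig(y)}\Big),\qquad \vp_\gam(v)=\int_v^\infty\om_\gam(y)\,dy.
\]
Then $L\vp_\gam=-(d-\gam)\om_\gam$. For $v\geq v_*$ the function $\vp_\gam$ is a constant multiple of $v^{1-\gam}$, and for $v\leq0$ the function $\om_\gam$ is an exponential. By scaling, $\vp_\gam/(\sig\om_\gam)$ lies between two positive constants which do not depend on $v_*$.

Since $D$ may vanish at some times, we correct $\vp_\gam$. Let
\[
\zeta(t)=\int_0^P(1-r/P)D(t+r)\,dr.
\]
Then $\zeta$ and $\dot\zeta$ are bounded, and by Assumption \ref{Ass2},
\[
D+\dot\zeta=\big(\Sigma(t+P)-\Sigma(t)\big)/P\geq c.
\]
The function $\vp=\vp_\gam-(d-\gam)\zeta\om_\gam$ satisfies \eqref{Hyp} with $\om=C\om_\gam$. Moreover,
\[
\vp=\vp_\gam\big(1+O(1/v_*)\big),\qquad \partial_t\vp+DL\vp\leq-c(d-\gam)\om_\gam+C\om_\gam/\sig.
\]
We apply Lemma \ref{Ito} with $\Psi=1$, and with either $\ka=0$ or $\ka(v)=\ka_0(v/V)$. Here $V\geq v_*$, and $\ka_0:\bbR\to[0,1]$ is a fixed smooth function which equals $1$ on $(-\infty,2]$ and $0$ on $[3,\infty)$. The constant $C_0$ does not depend on $V$ or $v_*$. Choose first $\eta$ small and then $v_*$ large. Since $\om\leq C\vp_\gam/v_*$, all the error terms are absorbed, and we obtain
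\begin{equation}\label{Lyap}
\bbE_{t_2}[\vp_\gam]+c\int_{t_1}^{t_2}\bbE_t[\om_\gam+\ka\vp_\gam]\,dt\leq2\,\bbE[\vp_\gam(v_{t_1})].
\end{equation}
From now on $v_*$ is fixed, and the constants may depend on it and on $\gam$.

\begin{lemma}\label{Est}
For all $t\geq0$, $t_1\geq t_0$, $V\geq v_*$ and integers $n\geq1$,
\begin{gather}
\bbP\Big\{\inf_{r\geq t_1}v_r\leq V\Big\}\leq C\,\bbE[\vp_\gam(v_{t_1})]/\vp_\gam(V),\label{Hit}\\
\bbE[\vp_\gam(v_{t_0+t})]\leq C(1+t)^{1-\gam},\label{Decay}\\
\bbE[\sig(v_{t_0+t})^n]\leq C_n(v_0+t)^n.\label{Mom}
\end{gather}
\end{lemma}

\begin{proof}
Take $\ka=\ka_0(\cdot/V)$. On the support of $\ka$ we have $\vp_\gam\geq\vp_\gam(3V)=3^{1-\gam}\vp_\gam(V)$. Hence by \eqref{Lyap},
\[
\bbE[1-\Psi_\infty]=\int_{t_1}^\infty\bbE_t[\ka]\,dt\leq C\,\bbE[\vp_\gam(v_{t_1})]/\vp_\gam(V).
\]
If $v_r\leq2V-V/2$ at some time $r\geq t_1$, then $v\leq2V$ during the next $c$ units of time, because $|\dot v|\leq C\sig$. In this case $\Psi_\infty\leq e^{-c}$, and \eqref{Hit} follows.

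Now take $\ka=0$, and put $y(t)=\bbE[\vp_\gam(v_{t_0+t})]$ and $a=\gam/(\gam-1)$. By \eqref{Lyap}, $y(t')\leq2y(t)$ for $t'\geq t$, and in particular $y\leq2\vp_\gam(v_*)$. We have $\om_\gam\geq c\min(\vp_\gam,\vp_\gam^a)$, and the function $\min(z,z^a)$ is comparable to a convex one. So Jensen's inequality gives $\bbE[\om_\gam(v_{t_0+t})]\geq cy(t)^a$. Using \eqref{Lyap} on the interval $[t_0+t,t_0+2t]$, we get $t\,y(2t)^a\leq Cy(t)$. Thus $z(t)=t^{\gam-1}y(t)$ satisfies $z(2t)^a\leq Cz(t)$. Since $a>1$ and $z$ is bounded on $[1,2]$, it is bounded on $[1,\infty)$. This proves \eqref{Decay}.

Finally, $\vp=\sig^n$ satisfies \eqref{Hyp} with $\om=C_n\sig^{n-1}$, and $|L\vp|\leq C_n\sig^{n-1}$. Lemma \ref{Ito} with $\eta=1$ gives \eqref{Mom} by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Acc}]
Let $\del\in(0,1)$. By \eqref{Hit} and \eqref{Decay}, for large $t$,
\[
\bbP\Big\{\inf_{r\geq t_0+t}v_r\leq t^{1-\del}\Big\}\leq Ct^{-\del(\gam-1)},
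\]
which is summable along $t=2^j$. By \eqref{Mom} with large $n$, the probabilities $\bbP\{\sig(v_{t_0+j})>j^{1+\del}\}$ are summable in $j$. Moreover, $\log\sig(v_t)$ has a bounded derivative in $t$. The Borel-Cantelli lemma shows that for the system \eqref{Cut},
\begin{equation}\label{Rate}
v_t=t^{1+o(1)},\qquad \bbP\text{-a.s.}
\end{equation}

Take $t_0=t_1=0$ and $V=v_*$ in \eqref{Hit}. Outside an event of probability $Cv_0^{1-\gam}$, the solution of \eqref{Cut} stays above $v_*$. It then solves \eqref{Red}, and by \eqref{Rate} its initial condition almost surely lies in $\cE$. The measure $m_{v_0}$ is an average of the measures $\bbP$ over $q$, and $\gam<d$ was arbitrary. This proves (i).

For (ii), let $\cE_n$ be the set of points of $\cE$ with $v(t)>v_*$ for all $t\geq n$. These sets increase to $\cE$, and on $\cE_n$ the orbit solves \eqref{Cut} after time $n$. The time $n$ map of \eqref{Newton} is a diffeomorphism. So (ii) follows from \eqref{Rate} with $t_0=n$ and Fubini's theorem.
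\end{proof}

\subsection{The limit laws}
We now prove Theorem \ref{Lim}, first for the system \eqref{Cut}. Let $T\to\infty$ with $t_0$ fixed and $v_0=O(T)$, and consider times $t_0\leq t_1\leq t_2=O(T)$. The derivative $\dot v$ is bounded when $v\leq v_*$, so on this time interval $v_t\geq-CT$.

\emph{Finite dimensional distributions.} Let $\la$ lie in a compact subset of $(0,\infty)$. Put $u(t)=(\Sigma(t_2)-\Sigma(t))/T$ and
\[
\vp(t,v)=(1+\la u(t))^{-d}\exp\Big(-\frac{\la v}{T(1+\la u(t))}\Big).
\]
A direct computation gives $\partial_t\vp+D(v\vp''+d\,\vp')=0$. For $v\geq-CT$ the bounds \eqref{Hyp} hold with $\om=C/T$. Since $\sig(v)=v$ for $v\geq v_*$, we also have
\[
|\partial_t\vp+DL\vp|\leq CT^{-1}\mathbf 1_{\{v<v_*\}}.
\]
By \eqref{Decay}, $\bbE[1/\sig(v_t)]$ and $\bbP\{v_t<v_*\}$ tend to $0$ as $t\to\infty$, uniformly in $v_0$.

Let $\Psi$ be a fixed smooth positive function on $S$, multiplied by a fixed number of factors $\exp(-\la_iv_{r_i}/T)$, where $r_i\leq t_1$ and the $\la_i\geq0$ are bounded. Then $\Psi$ is bounded, and by \eqref{Dist2} it is an admissible weight, uniformly in $T$. Lemma \ref{Ito} with $\ka=0$ has an error $C\eta+o(1)$ for every $\eta>0$. Therefore, uniformly in $\la$,
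\begin{equation}\label{Lap}
\bbE\big[\Psi e^{-\la v_{t_2}/T}\big]=\bbE\big[\Psi\,\vp(t_1,v_{t_1})\big]+o(1).
\end{equation}
The variables $v_t/T$ are bounded from below, so convergence of their Laplace transforms implies convergence in distribution.

Take first $t_1=t_0$, a fixed $v_0$ and $T=\Sigma(t_2)$, which is comparable to $t_2$ by Assumption \ref{Ass2}. Then \eqref{Lap} shows that the Laplace transform of $v_t/\Sigma(t)$ tends to $(1+\la)^{-d}$, which is the transform of the Gamma law in (i).

In the setting of (ii), the diffusion $Z$ satisfies
\[
\bbE[e^{-\la Z_{\tau+r}}\,|\,Z_\tau=z]=(1+\la D_*r)^{-d}\exp\Big(-\frac{\la z}{1+\la D_*r}\Big).
\]
Since $\vp(t_1,\cdot)$ is again an exponential, we can iterate \eqref{Lap}. This gives the convergence of the finite dimensional distributions to those of $Z$, started at $\lim v_0/T$. Both conclusions hold under every smooth positive density on $S$.

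\emph{Tightness.} Let $\Psi=1$ and $\ka=0$, and set $\Delta=(1+(v-v_{t_1})^2)^{1/2}$. The function $v_{t_1}$ is constant along solutions, and by \eqref{Dist2} it has bounded derivatives along $W_t$ for $t\geq t_1$. Hence \eqref{Key} and \eqref{Cancel} remain valid for functions which also depend on $v_{t_1}$ through $v-v_{t_1}$. Taking $\vp=\Delta^4$ and letting $n\to\infty$, we get
\[
\bbE_t[\Delta^4]\leq C+C\,\bbE_t[\Delta^3]+C\int_{t_1}^t\bbE_r[\sig\Delta^2+\Delta^3]\,dr.
\]
By \eqref{Mom}, $\bbE_r[\sig^2+\Delta^2]\leq CT^2$. By H\"older's inequality, $U=\sup_{t_1\leq t\leq t_2}\bbE_t[\Delta^4]$ therefore satisfies
\[
U\leq C+CU^{3/4}+CT(t_2-t_1)U^{1/2}.
\]
It follows that
\[
\bbE|v_{t_2}-v_{t_1}|^4\leq CT^2(t_2-t_1)^2
\]
when $t_2-t_1\geq1/T$. For shorter intervals the same bound follows from $|\dot v|\leq C\sig$ and \eqref{Mom}. Kolmogorov's criterion gives the tightness of $v_{T\tau}/T$ under $\bbP$, and hence under every bounded density.

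\emph{Removing the cut off.} Under $m_T$ the solutions of \eqref{Red} and \eqref{Cut} coincide for all $t\geq0$ with probability tending to $1$, by \eqref{Hit}. The above estimates are uniform in $q$, so the claim about $m_T$ follows.

Now let $m$ be as in the theorem. It is the limit in total variation of the measures $m(\cdot\,|\,\cE_n)$, so it suffices to consider one of these. Its image at time $t_0=n$ is absolutely continuous and carried by $\{v>v_*\}$, and after that time its orbits solve \eqref{Cut}. Disintegrate this image over $(q,v_0)$. Each conditional measure has a density on $S_q$, which is a limit in $L^1$ of smooth positive densities. So the limit laws hold for almost every conditional measure, and the limits do not depend on it. The time interval $[0,n]$ is negligible after rescaling, and dominated convergence completes the proof.\qed

\section{Application to periodic and non-stationary deformations}

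\subsection{Proof of Theorem \ref{Var}}
We have already seen that $D$ is bounded and continuous. For a fixed $t$, exponential decay of correlations gives
\[
\int\Big(\int_0^rb_t\circ\Phi_t^s\,ds\Big)^2d\mu_t=2D(t)r+O(1).
\]
Hence $D(t)\geq0$, with equality if and only if $b_t$ is an $L^2$ coboundary. By Liv\v sic's theorems \cite{Lv}, this happens if and only if $b_t$ integrates to zero over every closed orbit. The closed geodesics are nondegenerate, so they depend smoothly on $t$. By the first variation formula, the derivative of the length of such a geodesic is the integral of $\frac12(\partial_tg_t)(\xi,\xi)=-b_t$ along it. Thus $D\equiv0$ if and only if all the lengths are constant. For periodic $g_t$ the function $D$ is periodic, and Assumption \ref{Ass2} just means that $D\not\equiv0$.

Suppose that $D\equiv0$ and that the curvature is negative. By \cite{GK,CS}, a smooth symmetric $2$-tensor which integrates to zero along every closed geodesic is a Lie derivative of the metric. So $\partial_tg_t$ is the Lie derivative of $g_t$ along a smooth vector field $Y_t$. There are no nonzero Killing fields, so $Y_t$ is the unique solution of an elliptic equation, and it is smooth in $t$. The flow $\phi_t$ of $-Y_t$ satisfies $\partial_t(\phi_t^*g_t)=0$, and we take $\psi_t=\phi_t^{-1}$.\qed

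\subsection{Examples}
\subsubsection{Periodic and quasi-periodic deformations}
By Remark \ref{Vol}, Theorems \ref{Acc} and \ref{Lim} apply, after normalization, to every smooth periodic family of negatively curved metrics in which two members are not homothetic. An example is any nonconstant loop in the Teichm\"uller space of a closed surface.

More generally, let $g_t=G(t\alpha)$. Here $G$ is a smooth map from a torus to the Anosov metrics of a given volume, and the coordinates of $\alpha$ are rationally independent. By \eqref{Means}, $D(t)$ is the value at $t\alpha$ of a continuous nonnegative function on the torus. If some length is not constant, this function does not vanish identically. Unique ergodicity then gives Assumption \ref{Ass2} and the existence of $D_*>0$.

\subsubsection{Sequential deformations}
Let $G_1,\dots,G_r$ be smooth paths of Anosov metrics of unit volume, defined on $[0,1]$ and equal to one fixed metric near the endpoints. Suppose that each of them changes the length of some closed geodesic. For a sequence $(i_n)$ in $\{1,\dots,r\}$ set $g_t=G_{i_n}(t-n)$ on $[n,n+1]$. Then $\Sigma(n+1)-\Sigma(n)=D_{i_n}$, where the number $D_i>0$ depends only on $G_i$. Hence Theorem \ref{Acc} and Theorem \ref{Lim} (i) hold for \emph{every} sequence $(i_n)$, with $\Sigma(n)=\sum_{j<n}D_{i_j}$. In particular, they hold for every realization of independent but not identically distributed deformations.

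\subsubsection{A particle on a vibrating surface}
Donnay and Pugh \cite{DP} constructed closed surfaces in $\bbR^3$ with Anosov geodesic flows. Let $\iota_t$ be a smooth periodic family of embeddings which is $C^3$ close to one of these. A particle which slides without friction on the moving surface, in a smooth potential $V$, has the Lagrangian $\frac12|D\iota_t\dot q+\partial_t\iota_t|^2-V(\iota_tq)$. This is of the form considered in Section \ref{Sec2}, and the induced metrics are Anosov. Suppose that for some closed geodesic the ratio of its squared length to the area of the surface is not constant. Then most of the fast particles gain energy forever, at the rate $t^{2+o(1)}$, however small the vibration is.

\begin{thebibliography}{99}
\bibitem{BT} S. Bolotin and D. Treschev, {\em Unbounded growth of energy in nonautonomous Hamiltonian systems}, Nonlinearity 12 (1999), 365--388.
\bibitem{BL} O. Butterley and C. Liverani, {\em Smooth Anosov flows: correlation spectra and stability}, J. Mod. Dyn. 1 (2007), 301--322.
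\bibitem{CD} N. Chernov and D. Dolgopyat, {\em The Galton board: limit theorems and recurrence}, J. Amer. Math. Soc. 22 (2009), 821--858.
\bibitem{CR} J.-P. Conze and A. Raugi, {\em Limit theorems for sequential expanding dynamical systems on $[0,1]$}, Contemp. Math. 430 (2007), 89--121.
\bibitem{CS} C. Croke and V. Sharafutdinov, {\em Spectral rigidity of a compact negatively curved manifold}, Topology 37 (1998), 1265--1273.
\bibitem{DLS} A. Delshams, R. de la Llave and T. Seara, {\em A geometric approach to the existence of orbits with unbounded energy in generic periodic perturbations by a potential of generic geodesic flows of $\mathbb T^2$}, Comm. Math. Phys. 209 (2000), 353--392.
\bibitem{DeL} M. Demers and C. Liverani, {\em Recent progress in the application of transfer operators to dispersing billiards}, arXiv:2606.10155.
\bibitem{D05} D. Dolgopyat, {\em Averaging and invariant measures}, Mosc. Math. J. 5 (2005), 537--576.
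\bibitem{D08} D. Dolgopyat, {\em Fermi acceleration}, Contemp. Math. 469 (2008), 149--166.
\bibitem{DH} D. Dolgopyat and Y. Hafouta, {\em Rates of convergence in CLT and ASIP for sequences of expanding maps}, arXiv:2401.08802.
\bibitem{DL} D. Dolgopyat and C. Liverani, {\em Energy transfer in a fast-slow Hamiltonian system}, Comm. Math. Phys. 308 (2011), 201--225.
\bibitem{DP} V. Donnay and C. Pugh, {\em Anosov geodesic flows for embedded surfaces}, Ast\'erisque 287 (2003), 61--69.
\bibitem{Fe} E. Fermi, {\em On the origin of the cosmic radiation}, Phys. Rev. 75 (1949), 1169--1174.
\bibitem{GT} V. Gelfreich and D. Turaev, {\em Unbounded energy growth in Hamiltonian systems with a slowly varying parameter}, Comm. Math. Phys. 283 (2008), 769--794.
\bibitem{GL} S. Gou\"ezel and C. Liverani, {\em Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006), 189--217.
\bibitem{GK} V. Guillemin and D. Kazhdan, {\em Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980), 301--312.
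\bibitem{H} Y. Hafouta, {\em Limit theorems for some time dependent expanding dynamical systems}, Nonlinearity 33 (2020), 6421--6460.
\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, {\em Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{J} C. Jarzynski, {\em Chaotic adiabatic energy diffusion and the Fermi mechanism}, Phys. Rev. E 48 (1993), 4340--4350.
\bibitem{JS} C. Jarzynski and W. Swiatecki, {\em A universal asymptotic velocity distribution for independent particles in a time-dependent irregular container}, Nuclear Phys. A 552 (1993), 1--9.
\bibitem{Kl} W. Klingenberg, {\em Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. 99 (1974), 1--13.
\bibitem{Li} C. Liverani, {\em On contact Anosov flows}, Ann. of Math. 159 (2004), 1275--1312.
\bibitem{Lv} A. N. Liv\v sic, {\em Cohomology of dynamical systems}, Math. USSR Izv. 6 (1972), 1278--1301.
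\bibitem{LRA} A. Loskutov, A. Ryabov and L. Akinshin, {\em Properties of some chaotic billiards with time-dependent boundaries}, J. Phys. A 33 (2000), 7973--7986.
\bibitem{Ott} E. Ott, {\em Goodness of ergodic adiabatic invariants}, Phys. Rev. Lett. 42 (1979), 1628--1631.
\bibitem{PSV} G. Papanicolaou, D. Stroock and S. R. S. Varadhan, {\em Martingale approach to some limit theorems}, Papers from the Duke Turbulence Conference, Duke Univ., 1977.
\bibitem{SYZ} M. Stenlund, L.-S. Young and H. Zhang, {\em Dispersing billiards with moving scatterers}, Comm. Math. Phys. 322 (2013), 909--955.
\bibitem{Ul} S. Ulam, {\em On some statistical properties of dynamical systems}, Proc. 4th Berkeley Sympos. Math. Statist. and Prob., Vol. III (1961), 315--320.
\end{thebibliography}
\end{document}
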